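\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[left=3cm,right=3cm,bottom=3.4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\eps}{\epsilon}
\newcommand{\dvol}{\,d\mathrm{vol}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}
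\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Nonabelian Yang--Mills--Higgs and min-max in codimension three]{Nonabelian Yang--Mills--Higgs and \\ min-max minimal varieties in codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed Riemannian manifold of dimension $n\ge4$ we construct, by min-max, critical points of the $\SU(2)$-Yang--Mills--Higgs energy
$$\int_M\eps^{-1}|d_A\Phi|^2+\eps|F_A|^2+\eps^{-b}(1-|\Phi|^2)^2,\qquad 1<b<3,$$
which are smooth outside closed sets of finite $\Hm^{n-4}$-measure and whose energy measures converge, along sequences $\eps\to0$, to $4\pi$ times the weight of a nonzero stationary integral $(n-3)$-varifold. This is the nonabelian counterpart of the Pigati--Stern theorem, and it gives a gauge-theoretic proof of Almgren's existence theorem in codimension three. The main step is a local theorem, valid also without potential: critical points of bounded Morse index concentrate on a stationary integral varifold whenever their total Dirichlet and Yang--Mills energies agree in the limit. Without this balancing, integrality fails even for local minimizers. These results settle the integrality question of Parise, Pigati and Stern.
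\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Almgren \cite{Almgren} proved in the 1960s that a closed Riemannian manifold contains a nonzero stationary integral varifold of every dimension. In low codimension, we now know that such varieties can also be found as concentration sets of solutions to natural elliptic equations. For hypersurfaces this is done with the Allen--Cahn equation, through the work of Hutchinson--Tonegawa \cite{HT} and Guaraco \cite{Guaraco}. In codimension two, Pigati and Stern \cite{PS} showed that min-max solutions of the self-dual abelian Higgs equations concentrate on a stationary integral varifold.

The candidate in codimension three is the Yang--Mills--Higgs model with group $\SU(2)$. For a pair $u=(\Phi,A)$, consisting of a map $\Phi:M\to\su$ and a connection form $A\in\Omega^1(M;\su)$, and for parameters $\eps>0$ and $\lambda\ge0$, set
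\begin{equation}\label{energy}
E(u)=E_{\eps,\lambda}(u):=\int_Me(u),\qquad e(u):=\frac1\eps|d_A\Phi|^2+\eps|F_A|^2+\lambda(1-|\Phi|^2)^2.
\end{equation}
The critical points solve
\begin{equation}\label{ymh}
d_A^*d_A\Phi=2\eps\lambda(1-|\Phi|^2)\Phi,\qquad \eps^2d_A^*F_A+[\Phi,d_A\Phi]=0,
\end{equation}
and $\eps\to0$ is the \emph{large mass limit}. On a closed manifold some potential is needed, since $\lambda=0$ forces $d_A\Phi=0$. If $\lambda\ll\eps^{-3}$, the potential is invisible at scale $\eps$. The expected cross-sections of a concentrating solution are then Bogomolnyi monopoles on $\R^3$, whose energies are integer multiples of $4\pi$.

Parise, Pigati and Stern \cite{PPS} proved that these energies $\Gamma$-converge to $4\pi$ times the $(n-3)$-area. They asked whether the correspondence extends to critical points \cite[Question 1.1]{PPS}, and they predicted that nontrivial critical points exist on closed manifolds when $\eps^{-1}\ll\lambda\ll\eps^{-2}$ \cite[Remark 1.5]{PPS}. For the first order equations on asymptotically conical $G_2$-manifolds and Calabi--Yau $3$-folds, concentration on calibrated cycles was established by Li \cite{Li}; see also Fadel--Oliveira \cite{FO}. Badran \cite{Badran} recently obtained one direction of the general correspondence, by gluing monopoles along a given nondegenerate minimal submanifold under topological assumptions. For the other direction, Cheng, Fadel and Lara \cite{CFL} carried out a min-max construction and a bubbling analysis when $n=3$ and $\lambda\sim\eps^{-3}$, where the concentration set is finite. They single out a higher-dimensional result in the style of \cite{PS} as a goal.

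\begin{question}\label{q.main}
Do the equations \eqref{ymh} produce a stationary integral varifold of codimension three in every closed Riemannian manifold?
\end{question}

Three difficulties have no analogue in the abelian theory. First, the natural monotonicity formula for \eqref{ymh} is of codimension four, and no pointwise inequality of Modica type is available to improve it. Second, there are finite-energy solutions on $\R^3$ which are not monopoles \cite{TaubesNM}. Third, the Yang--Mills term is supercritical for $n\ge5$, so the existence of min-max solutions is a problem even for fixed $\eps$. We show that Question \ref{q.main} nevertheless has a positive answer.

\subsection{Min-max solutions on closed manifolds}\hfill\\
By a \emph{partially regular solution} on an $n$-manifold $\Omega$ we mean a smooth solution of \eqref{ymh} on an $\SU(2)$-bundle over $\Omega\setminus\mathcal S$, with $e(u)\in L^1_{loc}(\Omega)$, where $\mathcal S$ is closed and has locally finite $\Hm^{n-4}$-measure. Its Morse index is computed with variations compactly supported in $\Omega\setminus\mathcal S$. A set $\mathcal E\subset(0,1)$ has \emph{logarithmic density one} if $\{s:e^{-s}\in\mathcal E\}$ has density one at $+\infty$.

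\begin{theorem}\label{thm.minmax}
Let $(M^n,g)$ be a closed Riemannian manifold with $n\ge4$. Fix $b\in(1,3)$ and let $\lambda=\eps^{-b}$. There are a set $\mathcal E\subset(0,1)$ of logarithmic density one and partially regular solutions $u_\eps=(\Phi_\eps,A_\eps)$ of \eqref{ymh}, $\eps\in\mathcal E$, with $|\Phi_\eps|\le1$ and Morse index at most $14$, such that the following holds. Every sequence $\eps\to0$ in $\mathcal E$ has a subsequence along which
$$e(u_\eps)\dvol\wto^*4\pi|V|,$$
where $V$ is a nonzero stationary integral $(n-3)$-varifold in $M$. The measures $2\eps^{-1}|d_{A_\eps}\Phi_\eps|^2\dvol$ and $2\eps|F_{A_\eps}|^2\dvol$ have the same limit.
\end{theorem}

\begin{remark}
Nothing is assumed about the metric or the topology of $M$, and the proof does not use Almgren--Pitts theory. The solutions are limits of smooth pairs on the trivial bundle. In suitable local gauges they solve \eqref{ymh} in the sense of distributions across their singular sets. We do not know whether the singular sets can be nonempty. The index bound is only a convenient one; the optimal value is presumably $3$.
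\end{remark}

\subsection{Large mass limits of critical points with bounded index}\hfill\\
Theorem \ref{thm.minmax} rests on a local result, which includes the case $\lambda=0$.

\begin{theorem}\label{thm.int}
Let $\Omega$ be a Riemannian manifold without boundary, not necessarily complete, of dimension $n\ge4$. Let $u_j=(\Phi_j,A_j)$ be smooth solutions of \eqref{ymh} with bounded energy and $|\Phi_j|\le1$, where $\eps_j\to0$ and $\lambda_j\eps_j^3\to0$. Assume that
$$\int_K(1-|\Phi_j|)^2=o(\eps_j)\quad\text{for every compact }K\subset\Omega.$$
Pass to a subsequence such that
$$e(u_j)\dvol\wto^*\mu,\qquad\eps_j^{-1}|d_{A_j}\Phi_j|^2\dvol\wto^*\nu,\qquad\eps_j|F_{A_j}|^2\dvol\wto^*\kappa.$$
\begin{enumerate}[(i)]
\item We have $\mu=\nu+\kappa$ and $\nu\le\kappa$. In particular, $\nu=\kappa$ as soon as $\nu(\Omega)\ge\kappa(\Omega)$.
\item If $\nu=\kappa$, then $\mu=4\pi|V|$ for a stationary rectifiable $(n-3)$-varifold $V$.
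\item If moreover the Morse indices of the $u_j$ are bounded, then $V$ is integral.
\end{enumerate}
\end{theorem}

In \cite[Question 1.10]{PPS} it is asked whether an index bound alone makes the limit varifold integral. The answer is no: the balancing condition $\nu=\kappa$ cannot be dropped. The example is a Euclidean version of the Julia--Zee dyon \cite{JZ}.

\begin{proposition}\label{dyon}
For every real $\theta\ge1$ there are smooth pairs $u_\eps$ on $\R^{n-3}\times\R^3$ which minimize $E_{\eps,0}$ under compactly supported variations, with $|\Phi_\eps|\le1$ and $\int_K(1-|\Phi_\eps|)^2=O(\eps^2)$ on compact sets, such that
$$\mu=4\pi\theta\,\Hm^{n-3}\mres\R^{n-3},\qquad\nu=2\pi\theta^{-1}\,\Hm^{n-3}\mres\R^{n-3}.$$
\end{proposition}

\begin{proof}
Let $(\Psi,B)$ be the Bogomolnyi--Prasad--Sommerfield monopole of mass $\theta$ on $\R^3$. Thus $\int|d_B\Psi|^2=\int|F_B|^2=2\pi\theta$ and $0\le\theta-|\Psi(x)|\le\frac1{2|x|}$. Let $y_1$ be a coordinate on $\R^{n-3}$ and $t=\sqrt{\theta^2-1}$, and set
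$$\Phi:=\theta^{-1}\Psi,\qquad A:=B+t\Phi\,dy_1.$$
For $\eps=1$, the energy density of any pair is $|F_{\mathbb A}|^2$, where $\mathbb A=A+\Phi\,ds$ is the associated connection on $\R^n\times\R$. Here $\mathbb A=B+\Psi\,(t\,dy_1+ds)/\theta$ is the pullback of an instanton under an orthogonal projection $\R^{n+1}\to\R^4$. Let $\Theta$ be the suitably oriented volume form of the kernel. The inequality $\ang{F\wedge F}\wedge\Theta\le|F|^2\dvol$ holds for all connections and is an equality for $\mathbb A$. By Stokes' theorem, the integral of its left side over $\R^n\times(\R/\Z)$ does not change under compactly supported variations. So $(\Phi,A)$ is locally minimizing. Its energy density is $|d_B\Psi|^2+|F_B|^2$, and $|d_A\Phi|^2=\theta^{-2}|d_B\Psi|^2$. Now rescale by $\eps$.
\end{proof}

The point of Theorem \ref{thm.int}(i) is that balancing reduces to a single scalar inequality. Up to the negligible potential term, the difference of the two energies is the derivative of $E$ with respect to $\log(1/\eps)$. The min-max values stay bounded as $\eps\to0$, so Struwe's trick \cite{Struwe} of differentiating them in the parameter supplies this inequality.

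\subsection{Methods and related work}\hfill\\
We carry out the asymptotic analysis for smooth almost critical pairs, and use no pointwise estimates. Section \ref{sec.prelim} shows that, for fixed $\eps$, such pairs converge to partially regular solutions. Gauges under Morrey bounds and weak connections in supercritical dimension were developed in \cite{MR,TT,PR,CR}. Here we use $L^2$-minimizing gauges and treat them as almost minimizing harmonic maps, following Hardt--Lin \cite{HL}.

Section \ref{sec.mono} contains our replacement for the missing monotonicity formula: the points where some $(n-3)$-dimensional density ratio is large carry little Dirichlet energy. This is a quantitative relative of the dimension bounds in \cite{AS,DDG}. Estimates on thin sets for matrix fields with controlled divergence appear in \cite{DGPR,FT}, and the idea of testing such fields against Monge--Amp\`ere potentials is due to Serre \cite{Serre}. Our stress tensor is indefinite and its averages may have rank $n-4$; we deal with this by a martingale argument.

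Sections \ref{sec.rect} and \ref{sec.int} prove Theorem \ref{thm.int}. Integrality comes from slicing, in the spirit of \cite{PS}, together with Allard's constancy lemma \cite{Allard} and Taubes's classification of stable solutions on $\R^3$ \cite{TaubesSt}. An integrality theorem for stable phase transitions without a monotonicity formula was proved by De Rosa--Pigati \cite{DRP}. Section \ref{sec.minmax} proves Theorem \ref{thm.minmax}, using three-parameter families modelled on those of \cite{PS,CFL}.

\section{Preliminaries, notation, and compactness at fixed mass}\label{sec.prelim}

We follow the conventions of \cite{PPS}. Thus $\SU(2)=S^3\subset\mathbb H$, the Lie algebra $\su=\operatorname{Im}\mathbb H$ has its Euclidean norm, $d_A\Phi=d\Phi+[A,\Phi]$, $F_A=dA+A\wedge A$, and $|F|^2=\sum_{i<l}|F_{il}|^2$. Throughout,
$$k:=n-3,\qquad w:=1-|\Phi|^2.$$
Since the bracket is twice the vector product,
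\begin{equation}\label{split}
4|\Phi|^2|d_A\Phi|^2=|dw|^2+|[\Phi,d_A\Phi]|^2.
\end{equation}
The three-form $Z(u):=2\ang{d_A\Phi\wedge F_A}$ satisfies $|Z(u)|\le e(u)$ by \cite[Proposition 2.2]{PPS}. We need the following facts from \cite[Chapter IV]{JT} and \cite{TaubesSt}.

\begin{theorem}[Jaffe--Taubes, Taubes]\label{taubes}
Let $u$ be a smooth finite-energy solution of \eqref{ymh} on $\R^3$ with $\eps=1$ and $\lambda=0$. Then $|\Phi|$ has a limit at infinity. If this limit is $1$ and $u$ is stable under compactly supported variations, then $*d_A\Phi=\pm F_A$ and $\int|d_A\Phi|^2=\int|F_A|^2=2\pi N$ for an integer $N\ge0$.
\end{theorem}

\subsection{Almost critical pairs and the stress tensor}\hfill\\
A \emph{variation} is a compactly supported pair $v=(\varphi,a)$ of class $W^{1,2}\cap L^\infty$. We set
$$\|v\|_A:=\|\varphi\|_{L^\infty}+\|a\|_{L^\infty}+\|d_A\varphi\|_{L^2}+\|d_Aa\|_{L^2}.$$
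The first and second variations of the energy are given by
\begin{align}
\tfrac12E'(u)v&=\int\eps^{-1}\ang{d_A\Phi,d_A\varphi+[a,\Phi]}+\eps\ang{F_A,d_Aa}-2\lambda w\ang{\Phi,\varphi},\label{first}\\
\tfrac12E''(u)(v,v)&=\int\eps^{-1}\big(|d_A\varphi+[a,\Phi]|^2+2\ang{d_A\Phi,[a,\varphi]}\big)\label{second}\\
&\qquad+\eps\big(|d_Aa|^2+2\ang{F_A,a\wedge a}\big)+\lambda\big(4\ang{\Phi,\varphi}^2-2w|\varphi|^2\big).\notag
\end{align}
These quantities, and the class of variations, are invariant under gauge transformations of class $W^{1,2}$. The stress tensor is $T(u):=e(u)g-S(u)$, where in an orthonormal frame
$$S_{il}:=\frac2\eps\ang{(d_A\Phi)_i,(d_A\Phi)_l}+2\eps\sum_p\ang{F_{ip},F_{lp}}.$$
We have $0\le S\le2eg$, and
\begin{equation}\label{trace}
-eg\le T\le eg,\qquad\tr T=(k-1)e+2\eps^{-1}|d_A\Phi|^2+4\lambda w^2.
\end{equation}

\begin{definition}
Let $\eta\ge0$. A smooth pair $u$ is \emph{$\eta$-critical} if
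$$|E'(u)v|\le\eta\|v\|_A\qquad\text{and}\qquad\Big|\int\ang{T(u),\nabla X}\Big|\le\eta\|X\|_{W^{1,\infty}}$$
for all variations $v$ and all compactly supported Lipschitz vector fields $X$. It has \emph{$\eta$-index at most $I$} if there is no $(I+1)$-dimensional space of variations on which $E''(u)(v,v)<-\eta\|v\|_A^2$ for all $v\ne0$. When $I=0$ we call $u$ \emph{$\eta$-stable}.
\end{definition}

By mollification, it makes no difference to use only smooth $v$ and $X$ here. Smooth solutions are $0$-critical, and their $0$-index is their Morse index.

\emph{Rescaling by $r\le1$} means replacing $(g,\eps,\lambda)$ with $(r^{-2}g,\eps/r,r^3\lambda)$. This multiplies each term of the energy by $r^{-k}$ and preserves $\lambda\eps^3$. The old norms of $v$ and $X$ are at most $r^{-1}$ times the new ones, so the properties above persist with $r^{-n}\eta$ in place of $\eta$.

We shall use the standard monotonicity argument (cf.\ \cite{Price,AS}) in the following form. Let $\mu$ be a Radon measure and $T$ a divergence-free measure with values in symmetric tensors, such that $-\mu g\le T\le\mu g$. Testing with radial fields gives $(\tr T)(B_r)\le r\frac d{dr}\mu(B_r)+Cr^2\mu(B_r)$ for small $r$. Hence, for small $r_0$,
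\begin{equation}\label{mono}
\begin{gathered}
\text{if }(\tr T)(B_r(x))\ge d\,\mu(B_r(x))\text{ for all }r<r_0,\\
\text{then }e^{Cr}r^{-d}\mu(B_r(x))\text{ is nondecreasing on }(0,r_0).
\end{gathered}
\end{equation}

\begin{definition}\label{adm}
An \emph{admissible sequence} on $(\Omega,g)$ consists of metrics $g_j\to g$ in $C^\infty_{loc}$, parameters $\eps_j\to0$ and $\lambda_j\ge0$ with $\lambda_j\eps_j^3\to0$, and smooth $\eps_j^{3n}$-critical pairs $u_j$ with $|\Phi_j|\le1$ and locally bounded energy, such that $\int_Kw_j^2=o(\eps_j)$ on compact sets. It has \emph{bounded index} if the $\eps_j^{3n}$-indices are bounded.
\end{definition}

For such a sequence, we write $\mu_j=\nu_j+\kappa_j+\varpi_j$ for the energy measure and its three terms, in the order of \eqref{energy}. We also set
\begin{equation}\label{zdef}
z(u)(x):=\Big|\fint_{B_\eps(x)}Z(u)\Big|,\qquad\zeta_j:=z(u_j)\dvol.
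\end{equation}
The average in $z(u_j)$ is taken over the $g_j$-ball of radius $\eps_j$, using radial parallel transport. Elsewhere balls refer to $g$. After passing to a subsequence, $\mu_j,\nu_j,\kappa_j,\zeta_j$ and $T(u_j)\dvol$ have limits $\mu,\nu,\kappa,\zeta$ and $T$. The tensor $T$ is divergence-free, and $\zeta\le\mu$ by Fubini's theorem. Theorem \ref{thm.int} is a special case of the next statement.

\begin{theorem}\label{thm.adm}
For an admissible sequence, $\mu=\nu+\kappa$ and $\nu\le\kappa$. If $\nu=\kappa$, then $\mu=4\pi|V|$ for a stationary rectifiable $k$-varifold $V$. If in addition the sequence has bounded index, then $V$ is integral and $\zeta=\mu$.
\end{theorem}

\subsection{Minimizing gauges}\hfill\\
The following lemma requires no smallness of the curvature.

\begin{lemma}\label{gauge}
There are $q\in(2,3)$ and $C$, depending only on $n$, with the following property. For every smooth connection $A$ on a closed Euclidean ball $B$ of radius $R$ there is $\sigma\in W^{1,2}(B;S^3)$ such that $A'=\sigma^{-1}d\sigma+\sigma^{-1}A\sigma$ satisfies $d^*A'=0$ and $\|A'\|_{L^2(B)}\le CR\|F_A\|_{L^2(B)}$, and
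\begin{equation}\label{revh}
\Big(\fint_{B_r(x)}|A'|^q\Big)^{1/q}\le C\fint_{B_{2r}(x)}|A'|+Cr\Big(\fint_{B_{2r}(x)}|F_A|^2\Big)^{1/2}\quad\text{whenever }B_{2r}(x)\subset B.
\end{equation}
\end{lemma}

\begin{proof}
Let $B_r\subset B$ be any ball. In the radial gauge centered at $p\in B_r$, the connection form $A^p$ satisfies $|A^p(x)|\le2r\int_0^1|F_A|((1-t)p+tx)\,dt$. Square this and integrate over $(p,x)\in B_r\times B_r$, changing variables in $x$ for $t\ge\frac12$ and in $p$ for $t\le\frac12$. We find $p$ with
\begin{equation}\label{radial}
\|A^p\|_{L^2(B_r)}\le Cr\|F_A\|_{L^2(B_r)}.
\end{equation}
By the direct method, let $\sigma$ minimize $\int_B|d\sigma+A\sigma|^2$ in $W^{1,2}(B;S^3)$. The Euler--Lagrange equation is $d^*A'=0$, and \eqref{radial} on $B$ gives the $L^2$ bound.

On $B_r\subset B$ write $A'=h^{-1}dh+h^{-1}A^ph$, with $A^p$ as in \eqref{radial}. Then $h$ minimizes $\int|dh+A^ph|^2$ for its own boundary values. Let $\bar h$ be its mean and $r/2\le s<t\le r$, and let $\chi$ be a cutoff between $B_s$ and $B_t$. The map $\tilde h=h-\chi(h-\bar h)$ takes values in $\R^4$. Compose it with the central projection onto $S^3$ from a point $y\in B^4_{1/2}$, as in \cite{HL}. Since $\int_{B^4_{1/2}}|\tilde h-y|^{-2}dy\le C$, for some $y$ this gives a competitor on $B_t$ with Dirichlet energy at most $C\int_{B_t}|d\tilde h|^2$. Therefore
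$$\int_{B_s}|dh|^2\le C\int_{B_t\setminus B_s}|dh|^2+\frac C{(t-s)^2}\int_{B_r}|h-\bar h|^2+C\int_{B_r}|A^p|^2.$$
Hole filling, the Sobolev--Poincar\'e inequality and \eqref{radial} give
$$\fint_{B_{r/2}}|A'|^2\le C\Big(\fint_{B_r}|A'|^{\frac{2n}{n+2}}\Big)^{\frac{n+2}n}+Cr^2\fint_{B_r}|F_A|^2.$$
Fix $B_{2\rho}\subset B$ and let $f(x):=\int_{B_{2\rho}}|x-y|^{2-n}|F_A(y)|^2dy$. For all balls $B_r\subset B_{2\rho}$, the last term above is at most $C\fint_{B_r}f$. Also $(\fint_{B_{2\rho}}f^s)^{1/s}\le C_s\rho^2\fint_{B_{2\rho}}|F_A|^2$ for $1\le s<\frac n{n-2}$. Gehring's lemma now gives \eqref{revh} with the $L^2$ mean of $A'$ on the right. The usual interpolation and covering argument replaces it with the $L^1$ mean. For these standard steps see \cite[Chapter 6]{Giusti}.
\end{proof}

In this gauge $dA'=\sigma^{-1}F_A\sigma-A'\wedge A'$ in the sense of distributions. Since $d^*A'=0$ and $q/2>1$, elliptic estimates give, on each smaller ball $B'\Subset B$,
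\begin{equation}\label{compact}
\|A'\|_{L^q(B')}+\|A'\|_{W^{1,q/2}(B')}\le C(B',B)\big(\|F_A\|_{L^2(B)}+\|F_A\|_{L^2(B)}^2\big).
\end{equation}
Sets which are bounded in the norm on the left are precompact in $L^2(B')$.

\subsection{Compactness at fixed mass}\hfill\\
In the next statement, it suffices that each compact set lies in the domain of $u_j$ for large $j$.

\begin{proposition}\label{fixed}
Fix $\eps>0$. Let $g_j\to g$ in $C^\infty_{loc}(\Omega)$, $\lambda_j\to\lambda$ and $\eta_j\to0$. Let $u_j$ be $\eta_j$-critical pairs with $|\Phi_j|\le1$ and locally bounded energy. Along a subsequence, $e(u_j)\dvol\wto^*\bar\mu$ and $S(u_j)\dvol\wto^*\bar S$, and there is a partially regular solution $u$, with $|\Phi|\le1$, such that:
\begin{enumerate}[(i)]
\item $\lim_{r\to0}r^{4-n}\bar\mu(B_r(x))>0$ at every point $x$ of the singular set;
\item $|\Phi_j|\to|\Phi|$ and $|d_{A_j}\Phi_j|\to|d_A\Phi|$ in $L^2_{loc}(\Omega)$, and $Z(u_j)\wto Z(u)$ weakly in $L^1_{loc}(\Omega)$;
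\item $e(u)\dvol\le\bar\mu$ and $S(u)\dvol\le\bar S$;
\item if each $u_j$ has $\eta_j$-index at most $I$, then $u$ has Morse index at most $I$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: local limits.} Put $u_j$ in the gauge of Lemma \ref{gauge} on a coordinate ball. By \eqref{compact}, along a subsequence $A_j\to A$ in $L^2_{loc}$. Hence $F_{A_j}\wto F_A$ in $L^2_{loc}$, and we may assume $\Phi_j\wto\Phi$ in $W^{1,2}_{loc}$ and almost everywhere. A fixed smooth variation has bounded norm $\|\cdot\|_{A_j}$. So \eqref{ymh} holds for the limit in the sense of distributions, as do $d_AF_A=0$ and $d_Ad_A\Phi=[F_A,\Phi]$. For a cutoff $\chi$, the variation $(\chi(\Phi_j-\Phi),0)$ also has bounded norm, and \eqref{first} gives
$$\int\chi\ang{d_{A_j}\Phi_j,d_{A_j}\Phi_j-d_{A_j}\Phi}\to0.$$
Since $d_{A_j}\Phi\to d_A\Phi$ in $L^2_{loc}$, it follows that $d_{A_j}\Phi_j\to d_A\Phi$ in $L^2_{loc}$. This gives (ii), and (iii) follows from weak lower semicontinuity.

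\emph{Step 2: regularity.} By \eqref{trace}, the monotonicity \eqref{mono} applies to $\bar\mu$ with $d=n-4$. For a small $\delta=\delta(n)>0$, let
$$\mathcal S:=\{x:\lim_{r\to0}r^{4-n}\bar\mu(B_r(x))\ge\eps\delta^2\}.$$
This set is closed and has locally finite $\Hm^{n-4}$-measure. Given $x\notin\mathcal S$, take a small normal coordinate ball around $x$ and rescale it to $B_4$. By monotonicity we may assume that the metric is $\delta$-close to the Euclidean one and that
$$\limsup_{j\to\infty}\,r^4\fint_{B_r(y)}|F_{A_j}|^2\le C\delta^2\quad\text{for all }B_r(y)\subset B_4.$$
Apply Step 1 on $B_4$. For $y\in B_2$ and $r\le1$ set $\omega(r):=r(\fint_{B_r(y)}|A|^q)^{1/q}$. Lemma \ref{gauge} gives, in the limit,
\begin{equation}\label{omega}
\omega(1)\le C\delta,\qquad\omega(r)\le Cr\fint_{B_{2r}(y)}|A|+C\delta.
\end{equation}
Since $d^*A=0$, on $B_r(y)$ the form $A$ differs by a form with harmonic coefficients from $N:=d^*\Delta^{-1}(\mathbf 1_{B_r(y)}dA)$. As $dA=F_A-A\wedge A$, we have $r\fint_{B_r(y)}|N|\le C(\delta+\omega(r)^2)$. With \eqref{omega}, this gives for $\vartheta\le\frac14$
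$$\omega(\vartheta r)\le C\vartheta\,\omega(r)+C_\vartheta\big(\delta+\omega(r)^2\big).$$
Choose $\vartheta$ small and then $\delta$ small. Iterating, $\omega(r)\le C\delta$ for all $y\in B_2$ and $r\le1$.

Let $I_1$ be convolution with $|x|^{1-n}$ and let $W=|A|\mathbf 1_{B_2}$. The Fefferman--Phong inequality \cite{CF} states that $\|WI_1f\|_{L^p}\le C_p\|f\|_{L^p}\sup_{y,r}r(\fint_{B_r(y)}W^q)^{1/q}$ for $1<p<q$. Because $q>2$, duality gives
\begin{equation}\label{FP}
\|I_1(Wf)\|_{L^s(\R^n)}\le C_s\delta\|f\|_{L^s(\R^n)}\quad\text{for }2\le s<\infty.
\end{equation}
Let $D=d+d^*$ be the Euclidean operator and let $\Xi=(A,F_A,d_A\Phi)$. For $\chi\in C_c^\infty(B_2)$, the equations of Step 1 and the equations for $A$ take the form
$$D(\chi\Xi)=\partial(h\,\chi\Xi)+A\mathbin{\#}\chi\Xi+R,\qquad|h|\le C\delta,\quad|R|\le C'(1+|\Xi|)\mathbf 1_{\spt\chi}.$$
Here $\partial$ stands for first derivatives, $h$ accounts for the metric, and $|A\mathbin{\#}f|\le CW|f|$. Only $C'$ depends on $\eps$, $\lambda$ and $\chi$. Thus $\chi\Xi=\mathcal K(\chi\Xi)+D^{-1}R$, where $\mathcal Kf=D^{-1}(\partial(hf)+A\mathbin{\#}f)$. By the Calder\'on--Zygmund theorem and \eqref{FP}, for small $\delta$ the operator $\mathcal K$ has norm at most $\frac12$ on $L^s(\R^n)$ for all $2\le s\le2n$.

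If $\Xi\in L^s_{loc}(B_2)$, then $D^{-1}R\in L^2\cap L^{s'}(\R^n)$ whenever $0\le\frac1s-\frac1{s'}<\frac1n$. For $s'\le2n$, the Neumann series then gives $\Xi\in L^{s'}_{loc}(B_2)$. After finitely many steps $\Xi\in L^{2n}_{loc}$. It follows that $\Xi\in W^{1,n}_{loc}$, and the usual bootstrap shows that $(\Phi,A)$ is smooth on $B_2$.

\emph{Step 3: patching and index.} Cover $\Omega$ by countably many balls as in Step 1 and $\Omega\setminus\mathcal S$ by countably many balls $B_2$ as in Step 2, and take a diagonal subsequence. The transition maps between the gauges of $u_j$ on two balls solve $d\sigma=\sigma A_j^\beta-A_j^\alpha\sigma$. So they subconverge strongly in $W^{1,2}_{loc}$. The limits solve the limiting equation and the cocycle condition, and are smooth on overlaps of balls of the second kind. They define a bundle over $\Omega\setminus\mathcal S$ carrying a smooth solution $u$.

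Let $v$ be a smooth variation of $u$ supported in $\Omega\setminus\mathcal S$. Split it with a partition of unity, read each piece as a variation of $u_j$ in the corresponding local gauge, and add the pieces to get $v_j$. The map $v\mapsto v_j$ is linear. In each local gauge, $v_j$ is uniformly bounded and converges to $v$ in $W^{1,2}_{loc}$. Hence $\|v_j\|_{A_j}$ is bounded and, by \eqref{second}, $E''(u_j)(v_j,v_j)\to E''(u)(v,v)$. Applying this to a finite-dimensional space on which $E''(u)$ is negative definite proves (iv).
\end{proof}

\section{A substitute for codimension-three monotonicity}\label{sec.mono}

The aim of this section is to bound the density ratios $r^{-k}\mu_j(B_r(x))$ at all scales, outside a set which carries little of the measure $\nu_j+\varpi_j$. The test vector fields come from the following lemma.

\begin{lemma}\label{MA}
There is $m_0(k)>0$ such that, if $E\subset B_1^k$ is compact and $|E|<m\le m_0$, there is a smooth $Y:B_2^k\to\R^k$ with $DY$ symmetric and
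$$0\le DY\le\mathrm{Id},\qquad\tr DY\ge\tfrac12\text{ on }E,\qquad|Y|\le Cm^{1/k}.$$
\end{lemma}

\begin{proof}
Choose a smooth $f:\R^k\to(0,1]$ with $f=1$ on $E$ and $\int f\le2m$. If $k=1$, take $Y(x)=\int_0^xf$. Otherwise consider
$$\det D^2v=f(y+\nabla v)\text{ in }B_4,\qquad v=0\text{ on }\partial B_4.$$
The right side is smooth, positive and bounded, and $(|y|^2-16)/2$ is a strictly convex subsolution with the same boundary values. Under these conditions a smooth strictly convex solution exists \cite[Theorem 7.1]{CNS}. The map $G(y)=y+\nabla v(y)$ is injective and $DG\ge\mathrm{Id}$, so
$$\int_{B_4}\det D^2v\le\int_{B_4}(f\circ G)\det DG\le2m.$$
By Alexandrov's estimate $|v|\le Cm^{1/k}$, and by convexity $|\nabla v|\le Cm^{1/k}$ on $B_3$. For small $m$ we therefore have $G(B_3)\supset B_2$. Set $Y:=\nabla v\circ G^{-1}$, so that $DY=\mathrm{Id}-(\mathrm{Id}+D^2v)^{-1}\circ G^{-1}$. On $G^{-1}(E)$ we have $\det D^2v=1$, so $D^2v$ has an eigenvalue at least $1$ there. The claims follow.
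\end{proof}

\begin{proposition}\label{nonconc}
For every $\delta>0$ there are $\Lambda,\eta>0$, depending only on $n$ and $\delta$, with the following property. Let $\mu$ be an absolutely continuous measure on $B_2\subset\R^n$ of mass at most $1$. Let $\tau$ be a Borel field of symmetric matrices with $-\mathrm{Id}\le\tau\le\mathrm{Id}$ and $\tr\tau\ge k-1$. Suppose that
$$\Big|\int\ang{\tau,DX}\,d\mu\Big|\le\eta\Lip(X)$$
for all Lipschitz fields $X$ compactly supported in $B_2$. Then
$$\int_{H}(\tr\tau-k+1)\,d\mu\le\delta,\quad\text{where }H:=\{x\in B_1:\mu(B_r(x))>\Lambda r^k\text{ for some }r>0\}.$$
\end{proposition}

\begin{proof}
Let $\beta>0$ be small, $L:=\beta^{-2}$, $N:=\lceil\beta^{-1}\rceil$ and $\Lambda:=L^{Nk}$. We show that the integral is at most $C(\sqrt\beta+\eta)$. Constants depend only on $n$.

\emph{Step 1: stopping scales.} For $m\ge1$, call a ball $B_r(y)$ \emph{$m$-heavy} if $y\in B_1$ and $\mu(B_r(y))>(L^mr)^k$. This forces $r<L^{-m}$. Let $U_m$ be the union of the $m$-heavy balls, and set
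$$\rho_m(x):=\sup\{(r-|x-y|)^+:B_r(y)\text{ is $m$-heavy}\},$$
with $\sup\emptyset=0$. The function $\rho_m$ is $1$-Lipschitz, $U_m=\{\rho_m>0\}$, and $H\subset U_N$. If $B_r(y)$ is $(m+1)$-heavy, then $B_{Lr}(y)$ is $m$-heavy. Hence
\begin{equation}\label{rho}
\rho_{m+1}\le\rho_m/L.
\end{equation}
Take the half-open dyadic cubes of side at most $1$, translated by a vector $y_*\in[0,1]^n$ to be chosen. Let $\mathcal P_m$ consist of the maximal cubes $Q$ with $\diam Q\le\inf_Q\rho_m$. These partition $U_m$, and each cube of $\mathcal P_{m+1}$ lies in a cube of $\mathcal P_m$. By maximality,
\begin{equation}\label{whitney}
\diam Q\le\rho_m\le4\diam Q\quad\text{on }Q\in\mathcal P_m.
\end{equation}

\emph{Step 2: choice of a generation.} Let $\tau_m$ equal the $\mu$-average $\tau_Q$ of $\tau$ on each $Q\in\mathcal P_m$, and let $\tau_m=\tau$ off $U_m$. This is a bounded martingale in $L^2(\mu)$, so $\sum_m\|\tau_{m+2}-\tau_m\|^2_{L^2(\mu)}\le2n$. Also $\sum_m\mu(U_m\setminus U_{m+1})\le1$.

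Let $Q'$ be the closed concentric cube $(1-\beta)Q$, and let $b_m:=\sum_{Q\in\mathcal P_m}\mu(Q\setminus Q')$. By \eqref{whitney}, the cube of $\mathcal P_m$ containing a given point has one of three side lengths, which do not depend on $y_*$. So the mean of $b_m$ over $y_*$ is at most $3n\beta$. We can therefore choose $y_*$, and then $m\le N$, such that
\begin{equation}\label{gen}
\|\tau_{m+2}-\tau_m\|_{L^2(\mu)}^2+\mu(U_m\setminus U_{m+1})+b_m\le C\beta.
\end{equation}
Fix a compact set $K\subset U_{m+1}$ with $\mu(U_{m+1}\setminus K)\le\beta$. Let $\mathcal Q$ be the family of cubes $Q\in\mathcal P_m$ with $\mu(K\cap Q')>0$. It is finite by \eqref{whitney}.

\emph{Step 3: a field on one cube.} Fix $Q\in\mathcal Q$, and put $d=\diam Q$ and $t_Q:=\tr\tau_Q-k+1\ge0$. Since $\tau_Q\le\mathrm{Id}$, the $k$ largest eigenvalues of $\tau_Q$ are at least $t_Q/n$. Let $\pi$ be the orthogonal projection onto the $k$-plane spanned by corresponding eigenvectors.

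Consider the $(m+1)$-heavy balls which meet $Q$, and let $y_0$ be the center of one of them. The radius $r$ of any such ball satisfies $(L-1)r\le\sup_Q\rho_m\le4d$, so $r\le d/2$. Thus they all lie in $B_{3d}(y_0)$. The ball $B_{6d}(y_0)$ is not $m$-heavy, since otherwise $\rho_m>4d$ somewhere on $Q$. Any disjoint family of the balls under consideration therefore satisfies
$$\sum_ir_i^k\le L^{-(m+1)k}\mu(B_{6d}(y_0))\le(6d/L)^k.$$
By Vitali's covering lemma, the image of their union under $\pi$ has $k$-dimensional measure at most $C(d/L)^k$. This image contains the compact set
$$E:=\pi\Big(\bigcup_{x\in K\cap Q'}\overline B_{\beta\rho_{m+1}(x)}(x)\Big).$$
Apply Lemma \ref{MA} to $E$, at scale $3d$ around $\pi(y_0)$, and set $G:=Y\circ\pi$ on $B_{6d}(y_0)$. Then $|G|\le Cd/L$ and $|DG|\le C$. Moreover $\ang{\tau_Q,DG}\ge0$ everywhere, and $\ang{\tau_Q,DG}\ge t_Q/(2n)$ on $\pi^{-1}(E)$.

With a standard mollifier $\phi$ supported in $B_1$, define for $x\in Q$
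$$X_Q(x):=\int G(x+\beta\rho_{m+1}(x)y)\phi(y)\,dy,\qquad J_Q(x):=\int DG(x+\beta\rho_{m+1}(x)y)\phi(y)\,dy.$$
We have $|X_Q|\le Cd/L$, $|J_Q|\le C$ and $|DX_Q-J_Q|\le C\beta$, and
\begin{equation}\label{positive}
\ang{\tau_Q,J_Q}\ge\frac{t_Q}{2n}\mathbf 1_{K\cap Q'}\quad\text{on }Q.
\end{equation}
Differentiating the kernel gives $|DJ_Q|\le C/(\beta\rho_{m+1})$ on $Q\cap U_{m+1}$. By \eqref{rho}, the oscillation of $J_Q$ on any cube of $\mathcal P_{m+2}$ inside $Q$ is at most $C/(\beta L)=C\beta$.

\emph{Step 4: conclusion.} Take cutoffs $0\le\chi_Q\le1$, compactly supported in the interior of $Q$, with $\chi_Q=1$ on $Q'$ and $|D\chi_Q|\le C/(\beta\diam Q)$. Set $X:=\sum_{\mathcal Q}\chi_QX_Q$ and $J:=\sum_{\mathcal Q}\chi_QJ_Q$. Then $|DX-J|\le C\beta$ and $\Lip(X)\le C$. A cube of $\mathcal P_{m+2}$ inside $Q$ has diameter at most $4L^{-2}\diam Q$, so $J$ oscillates by at most $C\beta$ on it. Using this and \eqref{gen},
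$$\int\ang{\tau_m,J}\,d\mu\le\int\ang{\tau_{m+2},J}\,d\mu+C\sqrt\beta\le\int\ang{\tau,DX}\,d\mu+C\sqrt\beta\le C(\eta+\sqrt\beta).$$
On the other hand, \eqref{positive} and \eqref{gen} give
$$2n\int\ang{\tau_m,J}\,d\mu\ge\sum_{Q\in\mathcal Q}t_Q\,\mu(K\cap Q')\ge\int_{U_m}(\tr\tau-k+1)\,d\mu-C\beta.$$
Since $H\subset U_m$, the proof is complete.
\end{proof}

\begin{corollary}\label{density}
Consider an admissible sequence, a compact set $K\subset\Omega$ and $\delta>0$. There are $r_0,\Lambda>0$ such that, for $x_0\in K$, $r\le r_0$ and any number $m>\mu(\overline B_{2r}(x_0))$,
$$\limsup_{j\to\infty}\,(\nu_j+\varpi_j)\big(\{x\in B_r(x_0):\mu_j(B_s(x))>\Lambda m(s/r)^k\text{ for some }s\le r/4\}\big)\le\delta m.$$
\end{corollary}

\begin{proof}
Use normal coordinates at $x_0$, dilated by $1/r$, and divide $\mu_j$ by $m$. Let $\tau$ be the matrix of $T(u_j)/e(u_j)$ in the orthonormalized coordinate frame. For small $r_0$ and large $j$, the rescaled metric is as close as we wish to the Euclidean one in $C^1$. The hypotheses of Proposition \ref{nonconc} then follow from almost criticality and \eqref{trace}, and $(\tr\tau-k+1)\mu_j=2\nu_j+4\varpi_j$. Passing between geodesic and Euclidean balls changes $\Lambda$ by a factor of at most $2^k$.
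\end{proof}

\section{Concentration and rectifiability}\label{sec.rect}

In this section we fix an admissible sequence and prove the first two assertions of Theorem \ref{thm.adm}.

\subsection{The Dirichlet energy concentrates at the monopole scale}\hfill\\
On a ball of small energy the equations are almost linear. The part of $d_A\Phi$ orthogonal to $\Phi$ is massive, and so is small in the interior.

\begin{lemma}\label{small}
Fix a compact set $K$, $R\ge1$ and $t>0$. There is $c>0$ such that the following holds for large $j$. Let $x\in K$, $r=R\eps_j$ and $B=B_r(x)$, and let $\bar w$ be the mean of $w_j$ on $B$. If $\eps_j^n\le r^{-k}\mu_j(4B)\le c$, then
$$\frac1{\eps_j}\int_B|[\Phi_j,d_{A_j}\Phi_j]|^2+\nu_j\big(B\cap\{|w_j-\bar w|>t/2\}\big)\le C(n)R^{-2}\mu_j(4B).$$
\end{lemma}

\begin{proof}
Otherwise the inequality fails along a subsequence, on balls with $E_j:=r^{-k}\mu_j(4B)\to0$. Rescale by $r$. We obtain pairs on $B_4$ with energy $E_j$, with $\eps=1/R$ and $\lambda_j\to0$, for metrics converging to the Euclidean one. They are $E_j^2$-critical, because $r^{-n}\eps_j^{3n}\le\eps_j^{2n}\le E_j^2$.

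Use the gauge of Lemma \ref{gauge} on $B_3$, and let $\bar\Phi_j$ be the mean of $\Phi_j$ there. Set
$$a_j:=E_j^{-1/2}A_j,\qquad\varphi_j:=E_j^{-1/2}(\Phi_j-\bar\Phi_j),\qquad\psi_j:=E_j^{-1/2}d_{A_j}\Phi_j=d\varphi_j+[a_j,\Phi_j].$$
By \eqref{compact}, along a subsequence $a_j\to a$ in $L^2_{loc}$, $\varphi_j\wto\varphi$ in $W^{1,2}$, and $\Phi_j$ converges in $L^2$ to a constant $\Phi_0$. Hence $\psi_j\wto\psi:=d\varphi+[a,\Phi_0]$ and $E_j^{-1/2}F_{A_j}\wto f:=da$ in $L^2$, with $\eps\int|f|^2\le1$. Note that $\|\lambda_jw_j\|_{L^2}\le\sqrt{\lambda_jE_j}$. Dividing \eqref{first} by $E_j^{1/2}$ and passing to the limit gives
\begin{equation}\label{linear}
d^*\psi=0,\qquad\eps^2d^*f+\xi=0,\qquad\text{where }\xi:=[\Phi_0,\psi].
\end{equation}
Next test \eqref{first} with $(\chi(\Phi_j-\bar\Phi_j),0)$, for a cutoff $\chi$, and divide by $E_j$. This gives
$$\int\chi|\psi_j|^2=\int\ang{\psi_j,\chi[a_j,\bar\Phi_j]-\varphi_j\,d\chi}+o(1)\longrightarrow\int\ang{\psi,\chi[a,\Phi_0]-\varphi\,d\chi}=\int\chi|\psi|^2.$$
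So $\psi_j\to\psi$ in $L^2_{loc}$. Since $w_j-\bar w\to0$ in measure, the second term in the statement is $o(E_j)$.

Finally, $d\xi=[\Phi_0,[f,\Phi_0]]\in L^2$ and $\ang{f,d\xi}=|[f,\Phi_0]|^2\ge0$. Testing the second equation of \eqref{linear} with $\chi^2\xi$ gives
$$\int\chi^2|\xi|^2=-\eps^2\int\ang{f,d(\chi^2\xi)}\le2\eps^2\int|\chi||d\chi||f||\xi|.$$
Hence $\eps^{-1}\int_{B_1}|\xi|^2\le C\eps^3\int|f|^2\le CR^{-2}$. The left side is the limit of the first term in the statement divided by $E_j$. This is a contradiction if $C(n)$ is large.
\end{proof}

We also record a consequence of the Poincar\'e inequality. Fix a small $r_1>0$, and suppose that $\mu_j(B_s(x))\le\Lambda s^k$ for all $s\le r_1$. Since $|dw_j|\le2|d_{A_j}\Phi_j|$, the mean oscillation of $w_j$ on $B_s(x)$ is at most $C(\Lambda\eps_j/s)^{1/2}$. Sum over dyadic radii and use $w_j\to0$ in $L^2_{loc}$. We get
\begin{equation}\label{telescope}
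\fint_{B_s(x)}w_j\le C(\Lambda\eps_j/s)^{1/2}+o(1)\quad\text{for all }s\le r_1,
\end{equation}
where $o(1)$ is uniform in $s$ and locally uniform in $x$.

\begin{proposition}\label{conc}
Let $K\subset\Omega$ be compact. Then $\varpi_j(K)\to0$. Moreover, for every $\delta>0$ there are $R,c>0$ such that
$$\limsup_{j\to\infty}\nu_j(K\setminus G_j)\le\delta,\quad\text{where }G_j:=\{x\in K:\mu_j(B_{R\eps_j}(x))\ge c\eps_j^k\}.$$
\end{proposition}

\begin{proof}
Fix $t\in(0,\frac12)$. The constants $C$ below do not depend on $t$. Let $\chi\ge0$ be a cutoff equal to $1$ near $K$. We test \eqref{first} with $(\chi\min\{w_j,t\}\Phi_j,0)$, which has bounded norm, and obtain
\begin{equation}\label{long}
\begin{aligned}
\int_{\{w_j\le t\}}\chi\Big(\frac{|dw_j|^2}{2\eps_j}+2\lambda_jw_j^2|\Phi_j|^2\Big)&\le t\int\chi\,d\nu_j+\frac1{\eps_j}\int|d\chi|\,w_j|dw_j|+o(1)\\
&\le Ct+o(1).
\end{aligned}
\end{equation}
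Here we used that locally $\|w_j\|_{L^2}=o(\eps_j^{1/2})$ and $\|dw_j\|_{L^2}=O(\eps_j^{1/2})$.

Cover $K$ by small balls of a fixed radius $4r_1$ whose doubles have bounded overlap, and apply Corollary \ref{density} on each. We find $\Lambda$ such that the sets
$$K_j:=\{x\in K:\mu_j(B_s(x))\le\Lambda s^k\text{ for all }s\le r_1\}$$
satisfy $\limsup_j(\nu_j+\varpi_j)(K\setminus K_j)\le t$. By \eqref{telescope}, we can fix $R\ge t^{-1/2}$ such that, for large $j$, the mean $\bar w$ of $w_j$ on any ball of radius $r=R\eps_j$ centered in $K_j$ is at most $t/2$. Cover $K_j$ by such balls $B$, so that the balls $4B$ have bounded overlap.

On $B\cap\{w_j>t\}$ we have $|w_j-\bar w|\ge w_j/2>t/2$. The Poincar\'e inequality gives
$$\varpi_j(B\cap\{w_j>t\})\le4\lambda_j\int_B|w_j-\bar w|^2\le C\lambda_j\eps_j^3R^2\nu_j(B).$$
Summing over $B$ and using \eqref{long}, we get $\limsup_j\varpi_j(K)\le Ct$. This proves the first claim.

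Let $c$ be given by Lemma \ref{small}. The balls with $r^{-k}\mu_j(4B)<\eps_j^n$ carry total energy $O(\eps_j^{n-3})=o(1)$. If $r^{-k}\mu_j(4B)>c$, then $B\cap K\subset G_j$, where we define $G_j$ using $5R$ in place of $R$. Lemma \ref{small} applies to the remaining balls. On their union, it bounds by $Ct$ both $\nu_j(\{w_j>t\})$ and the integral of $\eps_j^{-1}|[\Phi_j,d_{A_j}\Phi_j]|^2$. By \eqref{split} and \eqref{long}, the part of this union where $w_j\le t$ then also has $\nu_j$-measure at most $Ct+o(1)$. Thus $\limsup_j\nu_j(K\setminus G_j)\le Ct$.
\end{proof}

In particular $\mu=\nu+\kappa$, and \eqref{trace} becomes
\begin{equation}\label{trlim}
\tr T=(k-1)\mu+2\nu.
\end{equation}

\subsection{The sign of the discrepancy and rectifiability}\hfill\\
Let $\Sigma:=\{x\in\Omega:\limsup_{r\to0}r^{-k}\mu(B_r(x))>0\}$.

\begin{lemma}\label{lower}
We have $\nu(\Omega\setminus\Sigma)=0$.
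\end{lemma}

\begin{proof}
Fix $K$ and $\delta$, and let $G_j$, $R$, $c$ be as in Proposition \ref{conc}. Let $\nu'$ be a subsequential limit of $\nu_j\mres G_j$. Then $\nu'\le\nu$ and $(\nu-\nu')(\operatorname{int}K)\le\delta$. So it suffices to show that $\nu'(K\setminus\Sigma)=0$.

Let $x_0\in(K\cap\spt\mu)\setminus\Sigma$ and $\delta'>0$. Apply Corollary \ref{density} with $\delta'$ and $m=2\mu(\overline B_{2r}(x_0))$. Since $m=o(r^k)$, we have $\Lambda m(R/r)^k<c$ for small $r$. For large $j$, the set $G_j\cap B_r(x_0)$ is then contained in the set of that corollary, as we see by taking $s=R\eps_j$. Hence $\nu'(B_r(x_0))\le\delta'm$. As $\delta'$ was arbitrary,
$$\nu'(B_r(x_0))=o\big(\mu(\overline B_{2r}(x_0))\big)\quad\text{as }r\to0.$$
For $\mu$-almost every $x_0$ we have $\liminf_{r\to0}\mu(\overline B_{2r}(x_0))/\mu(B_r(x_0))<\infty$. Indeed, otherwise $\mu(B_r(x_0))=o(r^n)$, which happens only on a $\mu$-null set. By differentiation of measures, $d\nu'/d\mu=0$ at $\mu$-almost every point of $K\setminus\Sigma$.
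\end{proof}

\begin{proposition}\label{rect}
We have $\nu\le\kappa$. If $\nu=\kappa$, then $\mu$ is $k$-rectifiable and $T=P_x\,\mu$, where $P_x$ is the orthogonal projection onto the approximate tangent plane. In this case $\mu=4\pi|V|$ for a stationary rectifiable $k$-varifold $V$.
\end{proposition}

\begin{proof}
Suppose that $\lim_{r\to0}\nu(B_r(x))/\mu(B_r(x))>\frac12$. By \eqref{trlim}, the monotonicity \eqref{mono} holds at $x$ with some $d>k$, so $x\notin\Sigma$. Thus $\nu\le\mu/2$ on $\Sigma$. Off $\Sigma$ the same holds by Lemma \ref{lower}. This proves $\nu\le\kappa$.

If $\nu=\kappa$, then $\tr T=k\mu$, and \eqref{mono} shows that $\lim_{r\to0}r^{-k}\mu(B_r(x))$ exists and is finite everywhere. Since $\mu=2\nu$, Lemma \ref{lower} shows that it is positive $\mu$-almost everywhere. Preiss's theorem \cite{Preiss}, applied after a local isometric embedding in Euclidean space, says that such a measure is $k$-rectifiable.

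Write $T=\tau\mu$. Blowing up at a typical point $x$ with tangent plane $P$ gives $\int_P\ang{\tau(x),DX}\,d\Hm^k=0$ for all $X\in C_c^1(\R^n;\R^n)$. Taking fields which vanish on $P$ shows that $\tau(x)$ vanishes on $P^\perp$. Since $\tau(x)\le\mathrm{Id}$ and $\tr\tau(x)=k$, it is the projection onto $P$. Stationarity is now the equation $\dv T=0$.
\end{proof}

\section{Integrality}\label{sec.int}

We now complete the proof of Theorem \ref{thm.adm}. Assume that $\nu=\kappa$ and that the $\eps_j^{3n}$-indices are at most $I$. Because of balancing, it is enough to quantize the Dirichlet energy. This avoids any analysis of the curvature in neck regions.

\subsection{Reduction to a flat limit}\hfill\\
Among any $I+1$ disjoint open sets, $u_j$ is $(I+1)\eps_j^{3n}$-stable in at least one. Otherwise, by the Cauchy--Schwarz inequality, the span of $I+1$ destabilizing variations would violate the index bound. Hence, with at most $I$ exceptions, every point has a neighborhood in which $u_j$ is $(I+1)\eps_j^{3n}$-stable for infinitely many $j$.

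Let $x_0$ be a nonexceptional point at which $\mu$ has a tangent plane, with multiplicity $\theta>0$, and which is a Lebesgue point of $P_x$ and of $d\zeta/d\mu$. These conditions hold $\mu$-almost everywhere. Set $\alpha:=\frac{d\zeta}{d\mu}(x_0)\le1$. We must prove that
\begin{equation}\label{goal}
\theta\in4\pi\Z\qquad\text{and}\qquad\alpha=1.
\end{equation}
Rescale around $x_0$ and take a diagonal sequence. The conditions of Definition \ref{adm} are preserved. We obtain an admissible sequence on the Euclidean ball $B_4\subset\R^k\times\R^3$, still denoted $u_j$, which is $(I+1)\eps_j^{3n}$-stable and has limits
$$\mu=2\nu=\theta\,\Hm^k\mres\R^k,\qquad\zeta=\alpha\mu,\qquad T=P\mu,$$
where $P$ is the projection onto $\R^k$. We write points as $(y,x)\in\R^k\times\R^3$, and put $\mathcal C:=B_2^k\times B_2^3$. Since $S(u_j)\dvol\wto^*(\mathrm{Id}-P)\mu$, the nonnegative measures
$$\beta_j:=\sum_{i=1}^kS(u_j)(\partial_{y_i},\partial_{y_i})\dvol+\mu_j\mres\{|x|\ge\tfrac14\}$$
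satisfy $\beta_j(\mathcal C)\to0$. For a measure $\xi$ and $y\in B_1^k$, set
$$[\xi]_j(y):=\frac{\xi(B^k_{\eps_j}(y)\times B_1^3)}{|B^k_{\eps_j}|}.$$
The next lemma is a form of Allard's strong constancy lemma \cite{Allard}.

\begin{lemma}\label{const}
We have $[\mu_j]_j\to\theta$ in $L^1(B_1^k)$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(B_2^3;[0,1])$ equal $1$ on $B_1^3$, and let $f_j$ be the density of the projection of $\chi(x)\mu_j$ to $B_2^k$. Then $f_j\wto^*\theta$, and it suffices to show that $f_j$ is precompact in $L^1_{loc}(B_2^k)$.

Test the stress tensor with $\chi(x)Y(y)$, for $Y\in C^1_c(B_2^k;\R^k)$. Since $S(u_j)\ge0$ and $\beta_j(\mathcal C)\to0$, we have $S(u_j)(\partial_{y_i},\cdot)\to0$ in $L^1(\mathcal C)$. Therefore $|\int f_j\dv Y|\le o(1)\|DY\|_{L^\infty}$. By the Hahn--Banach theorem, $\nabla f_j=\dv H_j$ for matrix-valued measures $H_j$ of mass $o(1)$. After mollifying at a scale so small that $f_j$ changes by $o(1)$ in $L^1_{loc}$, we may take $H_j$ smooth. For a cutoff $\phi\ge0$ on $B_2^k$, we then have $\phi f_j=a_j+b_j$, where
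$$a_j:=\Delta^{-1}\dv\dv(\phi H_j),\qquad b_j:=\Delta^{-1}\dv(f_j\nabla\phi-H_j\nabla\phi)$$
and $\Delta=\dv\nabla$. The sequence $b_j$ is precompact in $L^1_{loc}$. The sequence $a_j$ tends to zero in distributions and, by the weak $(1,1)$ estimate, in measure. As $a_j^-\le|b_j|$, we get $a_j^-\to0$ in $L^1_{loc}$. Distributional convergence then gives $a_j\to0$ in $L^1_{loc}$.
\end{proof}

\subsection{Monopoles in the normal slices}

\begin{lemma}\label{bubbles}
Let $\delta\in(0,1)$. For all large $j$, and all $y\in B_1^k$ outside a set of measure at most $C(n,\theta)\delta$, there is an integer $N=N(j,y)\ge0$ with
$$\big|[\nu_j]_j(y)-2\pi N\big|\le2\delta,\qquad[\mu_j]_j(y)\ge4\pi N-\delta,\qquad[\zeta_j]_j(y)\ge4\pi N-\delta.$$
\end{lemma}

\begin{proof}
Apply Proposition \ref{conc} on $\overline{\mathcal C}$, with $\delta^2$ in place of $\delta$, to get $R$, $c$ and $G_j$. By Chebyshev's inequality and the maximal inequality in $\R^k$, for large $j$ every $y\in B_1^k$ outside a set of measure at most $C\delta$ satisfies
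\begin{gather}
[\nu_j\mres G_j^c]_j(y)\le\delta,\label{good1}\\
\mu_j(B_r^k(y)\times B_2^3)\le\delta^{-1}r^k,\qquad\beta_j(B_r^k(y)\times B_2^3)\le\beta_j(\mathcal C)^{1/2}r^k\qquad\text{for all }r\le1.\label{good2}
\end{gather}
Suppose that the conclusion fails at such points $y_j$ along a subsequence.

Consider the set $G_j\cap(B^k_{\eps_j}(y_j)\times B_1^3)$. By the first bound in \eqref{good2}, its $2R\eps_j$-separated subsets have bounded cardinality. By the second, it lies in $\{|x|\le\frac12\}$ for large $j$. Passing to a subsequence, we find $R'>0$ and points $x_j^1,\dots,x_j^L\in\overline B^3_{1/2}$, with $L\ge0$, such that $|x_j^l-x_j^{l'}|/\eps_j\to\infty$ for $l\ne l'$ and
\begin{equation}\label{cover}
G_j\cap(B^k_{\eps_j}(y_j)\times B_1^3)\subset\bigcup_{l=1}^LB^k_{\eps_j}(y_j)\times B^3_{R'\eps_j}(x_j^l).
\end{equation}

Fix $l$ and rescale by $\eps_j$ around $(y_j,x_j^l)$. The rescaled pairs have $\eps=1$ and $\lambda\to0$. They are $o(1)$-critical and $o(1)$-stable, and have locally bounded energy by \eqref{good2}. Proposition \ref{fixed} gives limits $\bar\mu$, $\bar S$ and a stable partially regular solution $u^l$ on $\R^n$.

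By \eqref{good2} and $\bar S\ge0$, we have $\bar S(\partial_{y_i},\cdot)=0$. Since $\bar\mu\,\mathrm{Id}-\bar S$ is divergence-free, $\partial_{y_i}\bar\mu=0$. Thus $\bar\mu$ is the product of Lebesgue measure on $\R^k$ and a measure on $\R^3$, which is finite by \eqref{good2}. In particular $\bar\mu(B_r)\le Cr^{n-3}$ for all balls. By Proposition \ref{fixed}(i), $u^l$ is smooth everywhere.

By Proposition \ref{fixed}(iii), the contractions of $d_A\Phi$ and $F_A$ with each $\partial_{y_i}$ vanish for $u^l$. Trivialize the bundle over $\{0\}\times\R^3$ and extend by parallel transport along $\R^k$. In this gauge, $u^l$ is the pullback of a finite-energy solution on $\R^3$. That solution is stable: test $E''(u^l)$ with $\chi(y/s)v(x)$, divide by $s^k$ and let $s\to\infty$. By \eqref{good2} and \eqref{telescope}, the mean of $1-|\Phi^l|^2$ over $B_s\subset\R^n$ is at most $C(\delta s)^{-1/2}$. So the limit of $|\Phi^l|$ at infinity in $\R^3$ equals $1$.

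By Theorem \ref{taubes}, there is an integer $N_l\ge0$ such that
$$Z(u^l)=\pm e(u^l)\,dx^1\wedge dx^2\wedge dx^3,\qquad\int_{\R^3}e(u^l)=2\int_{\R^3}|d_{A^l}\Phi^l|^2=4\pi N_l.$$
The sign is constant, so also $\int_{\R^3}z(u^l)=4\pi N_l$. Put $N:=\sum_lN_l$.

For fixed $s\ge R'$ and large $j$, the sets $B^k_{\eps_j}(y_j)\times B^3_{s\eps_j}(x_j^l)$ are disjoint subsets of $B^k_{\eps_j}(y_j)\times B_1^3$. On each of them the rescaled Dirichlet energy converges, by Proposition \ref{fixed}(ii). The rest of the cylinder contributes at most $\delta$ to $[\nu_j]_j(y_j)$, by \eqref{good1} and \eqref{cover}. Letting $s\to\infty$,
$$2\pi N\le\liminf_{j\to\infty}\,[\nu_j]_j(y_j)\le\limsup_{j\to\infty}\,[\nu_j]_j(y_j)\le2\pi N+\delta.$$
In the same way, Proposition \ref{fixed}(iii) gives $\liminf_j[\mu_j]_j(y_j)\ge4\pi N$. The rescaled functions $z(u_j)$ converge pointwise to $z(u^l)$, by the weak convergence of $Z$. So Fatou's lemma gives $\liminf_j[\zeta_j]_j(y_j)\ge4\pi N$. This contradicts the choice of $y_j$.
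\end{proof}

\begin{proof}[Proof of Theorems \ref{thm.adm} and \ref{thm.int}]
After Propositions \ref{conc} and \ref{rect}, only \eqref{goal} remains. By Lemma \ref{bubbles}, the functions
$$\big(2[\nu_j]_j-[\mu_j]_j\big)^+,\qquad\big(2[\nu_j]_j-[\zeta_j]_j\big)^+,\qquad\dist\big(2[\nu_j]_j,4\pi\Z\big)$$
tend to zero in measure on $B_1^k$. They are bounded by $2[\mu_j]_j$, so they tend to zero in $L^1$ by Lemma \ref{const}. The means of $2[\nu_j]_j$, $[\mu_j]_j$ and $[\zeta_j]_j$ on $B_1^k$ converge to $\theta$, $\theta$ and $\alpha\theta$. The first function therefore shows that $2[\nu_j]_j-[\mu_j]_j\to0$ in $L^1$, so that $2[\nu_j]_j\to\theta$ in $L^1$. The third then gives $\theta\in4\pi\Z$, and the second gives $\alpha\ge1$.
\end{proof}

\section{The min-max construction}\label{sec.minmax}

In this section we prove Theorem \ref{thm.minmax}. We take $M$ closed and $\lambda=\eps^{-b}$ with $1<b<3$. Identify $\su$ with $\R^3$ and let $D:=[-1,1]^3$. A \emph{sweepout} is a family $(u_y)_{y\in D}$ of smooth pairs on $M$, continuous in the $C^1$ topology, with $u_y=(y/|y|,0)$ for $y\in\partial D$. These boundary pairs have zero energy. Set
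$$c_\eps:=\inf_{(u_y)}\max_{y\in D}E(u_y).$$

We use twice the standard (Kuhn) triangulation of $\R^3$ with vertex set $\Z^3$. Its simplices have vertices $p$, $p+e_i$, $p+e_i+e_l$ and $p+(1,1,1)$, for $i\ne l$. Each vertex has $14$ neighbors and lies in $24$ simplices. If we color $p$ by $p_1+p_2+p_3$ modulo $4$, each simplex has one vertex of each color. We write $\chi_p$ for the piecewise affine hat function at $p$.

\subsection{Uniform bounds for the min-max values}

\begin{proposition}\label{bounds}
There are $c_0,C>0$ such that $c_0\le c_\eps\le C$ for all $\eps\le\frac1{10}$.
\end{proposition}

\begin{proof}
\emph{Upper bound.} Fix a smooth pair $u^0$ on $\R^3$ with $\Phi=x/|x|$ and $A=\frac12\Phi^{-1}d\Phi$ for $|x|\ge1$. In that region $d_A\Phi=0$ and $|F_A|\le C|x|^{-2}$, by \cite[Proposition 4.1]{PPS}. Triangulate $M$, and let $f:M\to\R^3$ be affine of rank three on each $n$-simplex. Then $f$ is Lipschitz and $f_*\mathrm{vol}\le C\mathcal L^3$. Choose smooth maps $f_\eps$ with $|f_\eps-f|\le\eps$ and $|df_\eps|\le C$. For $\xi\in\R^3$, let $u^\xi$ be the pullback of $u^0$ by $(f_\eps+\xi)/\eps$. Since $\lambda\le\eps^{-3}$,
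$$E(u^\xi)\le C\int_M\frac{\eps}{(\eps+|f+\xi|)^4}\le C\int_{\R^3}\frac{\eps\,dx}{(\eps+|x|)^4}\le C.$$
As $|\xi|\to\infty$, we have $u^\xi-(\xi/|\xi|,0)\to0$ in $C^1$. Setting $\xi=y/(1-\max_i|y_i|)$ gives a sweepout.

\emph{Lower bound.} Suppose that a sweepout has $\max_yE(u_y)\le c_0$. We first turn it into a pair on $\R^3$ with small energy on every unit ball and degree one at infinity.

Extend the family by $u_y=(y/|y|,0)$ outside $D$. For a large integer $N$ and $t\in\R^3$, set $u^t=(\Phi^t,A^t):=\sum_p\chi_p(t)u_{p/N}$. For each simplex $\Delta$ choose a vertex $p$ and put $h_\Delta:=e(u_{p/N})$, a function on $M$. For $t\in\Delta$, the difference $u^t-u_{p/N}$ and its $t$-derivatives tend to zero in $C^1(M)$ as $N\to\infty$, uniformly in $\Delta$.

In a convex coordinate chart of $M$, fix four small balls $D_0,\dots,D_3$. Choose points $x(p)$ independently and uniformly at random, each in the ball corresponding to the color of $p$. Extend $x$ to a piecewise affine map $\R^3\to M$; its Lipschitz constant is bounded. Every $t$ has a barycentric coordinate at least $\frac14$, so the law of $x(t)$ has bounded density. Hence the expectation of $\int_\Delta h_\Delta\circ x$ is at most $Cc_0$.

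Now fix the points $x(p)$ one at a time. By Markov's inequality, we can choose $x(p)$ so that, for each of the $24$ simplices containing $p$, the conditional expectation of this integral grows by a factor of at most $25$. In the end $\int_\Delta h_\Delta\circ x\le25^4Cc_0$ for every $\Delta$.

Define $\Psi(t):=\Phi^t(x(t))$ and $B(t):=A^t(x(t))\circ Dx(t)$. These are smooth on each simplex, and $\Psi$ and the tangential components of $B$ are continuous across faces. So their exterior derivatives have no singular part. Take $N$ large and mollify slightly. Since $\lambda\ge\eps^{-1}$, we obtain a smooth pair on $\R^3$ with
\begin{equation}\label{3d}
\int_{B_1(t)}\eps^{-1}\big(|d_B\Psi|^2+(1-|\Psi|)^2\big)+\eps|F_B|^2\le Cc_0\quad\text{for all }t\in\R^3.
\end{equation}
Moreover $B=0$ outside a compact set, and $\Psi(t)-t/|t|\to0$ at infinity. The Kato and Sobolev inequalities give $\|1-|\Psi|\|_{L^6(B_1(t))}\le C\sqrt{c_0\eps}$. Now dilate $\R^3$ by $1/\eps$. By this bound and \eqref{3d}, on every ball of radius $3$ we have
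$$\|1-|\Psi|\|_{L^6}+\|d_B\Psi\|_{L^2}+\|F_B\|_{L^2}\le C\sqrt{c_0}.$$

Take a locally finite cover of $\R^3$ by unit balls $U_i$. If $c_0$ is small, Uhlenbeck's theorem \cite{Uhlenbeck} gives a continuous gauge on $3U_i$ in which $\|B\|_{L^6}\le C\sqrt{c_0}$; where $B=0$ we keep the original gauge. Let $\psi_i$ be the section over $3U_i$ which in this gauge is the constant mean of $\Psi$. By the Poincar\'e inequality,
$$\|\psi_i-\Psi\|_{L^2(3U_i)}+\|d_B\psi_i\|_{L^6(3U_i)}+\big||\psi_i|-1\big|\le C\sqrt{c_0}.$$
If $U_i$ meets $U_l$, then $U_i\subset3U_l$, and the Kato and Morrey inequalities give $|\psi_i-\psi_l|\le C\sqrt{c_0}$ on $U_i$. Patch the $\psi_i$ with a partition of unity subordinate to the $U_i$. For small $c_0$, the result is a continuous map $\R^3\to\su\setminus\{0\}$ which is asymptotic to $t/|t|$ at infinity. This is impossible by degree theory.
\end{proof}

\subsection{Almost critical pairs with bounded index}\hfill\\
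The value $c_\eps$ does not change if we only use sweepouts with $|\Phi_y|\le1$. Indeed, given $\gamma>0$, choose a smooth $\phi:[0,\infty)\to[0,1]$ with $\phi(r)=r$ near $0$, $\phi(r)\ge\min\{r,1\}$ and $0\le\phi'\le1+\gamma$. Replacing $\Phi$ by $\phi(|\Phi|)\Phi/|\Phi|$ fixes the boundary pairs and multiplies the energy by at most $(1+\gamma)^2$.

The next lemma is a crude version of the second order min-max principle of Fang and Ghoussoub \cite{FG}. It is adapted to our norms, and it includes inner variations.

\begin{lemma}\label{deform}
Fix $\eps\le\frac1{10}$ and $\eta\in(0,1)$. There is $\gamma>0$ with the following property. Let $(u_y)$ be a sweepout with $|\Phi_y|\le1$ and $\max_yE(u_y)\le c_\eps+\gamma$. Then for every $\gamma'\in(0,c_\eps)$, some $u_y$ with $E(u_y)\ge c_\eps-\gamma'$ is $\eta$-critical and has $\eta$-index at most $14$.
\end{lemma}

\begin{proof}
Let $u$ be a smooth pair with $|\Phi|\le1$ and $E(u)\le c_\eps+1$. Let $v,v'$ be smooth variations and $X$ a smooth vector field, with $\|v\|_A,\|v'\|_A,\|X\|_{W^{1,\infty}}\le2\alpha\le2$. For small $t$, the map $\psi(x)=\exp_x(t^2X(x))$ is a diffeomorphism, and $\psi^*g=g+t^2\mathcal L_Xg+O(\alpha^2t^4)$ in $C^0$. The energy of the pushforward of a pair by $\psi$ is the energy of the pair in the metric $\psi^*g$. Also $T(u+tv+t^2v')=T(u)+O(\alpha t)$ in $L^1$. Therefore
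\begin{equation}\label{taylor}
\begin{gathered}
E\big(\psi_*(u+tv+t^2v')\big)\le E(u)+tE'(u)v+t^2\mathcal B_u(v,v',X)+C_1\alpha^2t^3,\\
\mathcal B_u(v,v',X):=\tfrac12E''(u)(v,v)+E'(u)v'+\int_M\ang{T(u),\nabla X},
\end{gathered}
\end{equation}
where $C_1$ depends only on $M$, $b$ and $\eps$. Fix a small $t\le\eta/(16C_1)$, and set $\gamma:=\eta t^2/32$.

Suppose that the conclusion fails. Triangulate $D$ by a fine rescaling of the standard triangulation. Below, $o(1)$ refers to the mesh tending to zero, and is uniform in $y$. Call a vertex $p$ \emph{active} if $E(u_p)\ge c_\eps-\gamma'$. At the other vertices, which include those on $\partial D$, set $(v_p,v_p',X_p)=0$. At the active vertices we choose smooth triples one at a time. Exactly one entry is nonzero, it has norm one, and
$$E'(u_p)v_p\le0,\qquad\mathcal B_{u_p}(v_p,v_p',X_p)\le-\eta/2.$$
If $u_p$ is not $\eta$-critical, we use $v_p'$ or $X_p$. Otherwise there is a $15$-dimensional space on which $E''(u_p)(v,v)<-\eta\|v\|_{A_p}^2$ for $v\neq0$. We pick $v_p$ in this space, $E''(u_p)$-orthogonal to the at most $14$ vectors $v_{p'}$ already chosen at neighboring vertices, and we adjust its sign.

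Set $(v_y,v'_y,X_y):=\sum_p\chi_p(y)(v_p,v_p',X_p)$ and $\alpha(y):=\sum_{p\text{ active}}\chi_p(y)$. The sweepout is continuous in $C^1$. Hence the norms $\|\cdot\|_{A_y}$ at points of a common simplex agree up to a factor $1+o(1)$, and $E'(u_y)$, $E''(u_y)$ and $T(u_y)$ agree up to $o(1)$ in the dual norms. So the three entries have norm at most $2\alpha(y)$, and
$$E'(u_y)v_y\le o(1),\qquad\mathcal B_{u_y}(v_y,v_y',X_y)\le-\frac\eta2\sum_{p\text{ active}}\chi_p(y)^2+o(1)\le-\frac\eta8\alpha(y)^2+o(1).$$
Deforming each $u_y$ as in \eqref{taylor} gives a sweepout $(\tilde u_y)$ with
$$E(\tilde u_y)\le E(u_y)-2\gamma\,\alpha(y)^2+o(1).$$
For a fine mesh, $\alpha(y)=1$ whenever $E(u_y)\ge c_\eps-\gamma'/2$. Hence $\max_yE(\tilde u_y)<c_\eps$, a contradiction.
\end{proof}

We now let the mass vary. Put $s=\log(1/\eps)$, and write $E^s$ for the energy and $c(s)$ for $c_\eps$. For a fixed pair $u$,
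\begin{equation}\label{ds}
\partial_sE^s(u)=\int_M\eps^{-1}|d_A\Phi|^2-\eps|F_A|^2+b\lambda w^2.
\end{equation}
We have $|\partial_sE^s|\le3E^s$ and $|\partial_s^2E^s|\le9E^s$. With Proposition \ref{bounds}, this shows that $c$ is bounded and Lipschitz on $[s_0,\infty)$, where $s_0=\log10$.

\begin{lemma}\label{struwe}
Suppose that $c$ is differentiable at $s>s_0$. Then there are $\eta_i\to0$ and $\eta_i$-critical pairs $u_{s,i}$ for $E^s$, with $|\Phi_{s,i}|\le1$ and $\eta_i$-index at most $14$, such that
$$E^s(u_{s,i})\to c(s),\qquad\liminf_{i\to\infty}\partial_sE^s(u_{s,i})\ge c'(s).$$
\end{lemma}

\begin{proof}
Fix $\eta$, and let $\gamma$ be given by Lemma \ref{deform}. For small $h>0$, take a sweepout with $|\Phi_y|\le1$ and $\max_yE^{s-h}(u_y)\le c(s-h)+h^2$. Then $\max_yE^s(u_y)\le c(s)+Ch\le c(s)+\gamma$. So it contains an $\eta$-critical pair $u$ for $E^s$, of $\eta$-index at most $14$, with $E^s(u)\ge c(s)-h^2$. For this pair,
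$$\partial_sE^s(u)\ge\frac{E^s(u)-E^{s-h}(u)}h-Ch\ge\frac{c(s)-c(s-h)}h-Ch.$$
Now let $\eta$ and $h$ tend to zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm.minmax}}\hfill\\
For each point $s>s_0$ of differentiability of $c$, apply Proposition \ref{fixed} to the pairs $u_{s,i}$. We obtain a partially regular solution $u_s$, with $|\Phi_s|\le1$ and Morse index at most $14$, and a measure $\bar\mu_s$ such that
\begin{equation}\label{defect}
e(u_s)\dvol\le\bar\mu_s,\qquad\bar\mu_s(M)=c(s).
\end{equation}
As $i\to\infty$ along the subsequence, the Dirichlet and potential energy densities of $u_{s,i}$ converge in $L^1$ to those of $u_s$. The functions $z(u_{s,i})$ of \eqref{zdef} are uniformly bounded and converge pointwise to $z(u_s)$, hence also in $L^1$.

Let $s_j\to\infty$ be any sequence of such points, and $\eps_j=e^{-s_j}$. Choose $\tilde u_j:=u_{s_j,i(j)}$, with $i(j)$ so large that:
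\begin{itemize}
\item $\tilde u_j$ is $\eps_j^{3n}$-critical and has $\eps_j^{3n}$-index at most $14$;
\item $\partial_sE^{s_j}(\tilde u_j)\ge c'(s_j)-1/j$;
\item $e(\tilde u_j)\dvol$ is within $1/j$ of $\bar\mu_{s_j}$ in the dual of $C^1(M)$;
\item the three $L^1$ convergences above hold up to an error $1/j$.
\end{itemize}
The energies are bounded, so $\int_M\tilde w_j^2\le C\eps_j^b=o(\eps_j)$. Also $\lambda_j\eps_j^3\to0$. Thus $(\tilde u_j)$ is an admissible sequence with bounded index. Pass to a subsequence along which its measures converge, to $\mu,\nu,\kappa,\zeta$, and along which $c'(s_j)$ converges. By \eqref{ds} and Theorem \ref{thm.adm},
\begin{equation}\label{sign}
\lim_{j\to\infty}c'(s_j)\le\nu(M)-\kappa(M)\le0.
\end{equation}
Since the sequence was arbitrary, $c'(s)^+\to0$ as $s\to\infty$. As $c$ is bounded,
$$\frac1S\int_{s_0}^S|c'|=\frac2S\int_{s_0}^S(c')^+-\frac{c(S)-c(s_0)}S\longrightarrow0\quad\text{as }S\to\infty.$$
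Hence $c'(s)\to0$ along a set of differentiability points which has density one at infinity. Let $\mathcal E$ be the corresponding set of values $\eps=e^{-s}$, and let $u_\eps:=u_s$.

Now take $\eps_j\to0$ in $\mathcal E$, and let $\tilde u_j$ and its limit measures be as above. Then \eqref{sign} gives $\nu(M)=\kappa(M)$, and so $\nu=\kappa$. By Theorem \ref{thm.adm},
$$\zeta=\mu=4\pi|V|$$
for a stationary integral $(n-3)$-varifold $V$. It is nonzero, because $\mu(M)=\lim_jc(s_j)\ge c_0$.

It remains to see that the solutions $u_{\eps_j}$ have the same limit as the $\tilde u_j$. In other words, the loss of energy allowed by \eqref{defect} must vanish as $j\to\infty$. Since $\bar\mu_{s_j}\wto^*\mu$, every subsequential limit of $e(u_{\eps_j})\dvol$ is at most $\mu$. On the other hand, $|Z|\le e$ and Fubini's theorem give
$$\liminf_{j\to\infty}\int_Me(u_{\eps_j})\ge\liminf_{j\to\infty}\int_Mz(u_{\eps_j})=\lim_{j\to\infty}\int_Mz(\tilde u_j)=\zeta(M)=\mu(M).$$
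Therefore $e(u_{\eps_j})\dvol\wto^*4\pi|V|$. By the choice of $\tilde u_j$, the Dirichlet part of this measure converges to $\nu=2\pi|V|$ and the potential part to zero. So the Yang--Mills part converges to $2\pi|V|$ as well. \qed

\end{document}
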